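\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\one{{\bf 1}}
\def\eps{\varepsilon}
\def\Er{{\mathcal E}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Delocalization of all eigenvectors of random regular digraphs of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be the adjacency matrix of a uniform random $d$-regular digraph on $n$ vertices, with $d\ge3$ fixed. We prove that with high probability every unit eigenvector $v$ orthogonal to the constants, including those at the spectral edge, satisfies
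$$\|v\|_\infty\le n^{-1/2+o(1)},$$
and that the empirical distribution of the coordinates of $\sqrt n\,v$ is within $n^{-c}$ of a Gaussian law of unit variance. This gives the no-gaps estimate
$$\min_{|I|=m}\|v_I\|_2\ge c\,(m/n)^{3/2},\qquad m\ge n^{1-c}.$$
We find the exact asymptotics of this minimum for real eigenvectors and for eigenvalues off the real axis. The results hold for $d=2$ away from the eigenvalue $0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main definitions and earlier results}

Fix $d\ge2$. Let $A$ be uniform among the $n\times n$ zero-one matrices whose row and column sums all equal $d$. One may also require a zero diagonal. The matrix $A$ preserves $\one^\perp$, and we call its eigenvectors in that subspace \emph{nontrivial}. For a unit vector $v$, let $v_I$ be its restriction to $I\subset[n]$, and let $\mu_v$ be the empirical distribution of the numbers $\sqrt n\,v_x$.

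A uniform random unit vector has sup-norm $n^{-1/2+o(1)}$, and its measure $\mu_v$ is nearly Gaussian. It also has \emph{no gaps}: the least value of $\|v_I\|_2$ over $|I|=m$ has order $(m/n)^{3/2}$ over $\R$ and $m/n$ over $\C$.

Much is known about these properties for eigenvectors of dense matrices with independent entries. Sup-norm bounds were proved in \cite{RV1,CL}, and Gaussian fluctuations of coordinates in \cite{DYYY}. No-gaps delocalization was introduced in \cite{RV2} and improved in \cite{LO}. Lytova and Tikhomirov \cite{LT} reached the exponents $3/2$ and $1$, up to logarithmic factors.

One of the motivations given in \cite{LT} is the spectral theory of sparse regular digraphs, where much less is known about eigenvectors. The closest work is by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY}. For large $d$, they bound the $i$-th largest coordinate of a nontrivial eigenvector by $d^3(n/i)^6$ times the $\lfloor cn\rfloor$-th largest. They also show that level sets have size $O(n\log^2d/\log n)$.

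For fixed $d$, Coste \cite{Coste} confined the nontrivial eigenvalues to the disc of radius $\sqrt d+o(1)$. Adhikari and Dembo \cite{AD} proved a local law for the Hermitization on polynomially small scales, and He and Huang \cite{HH} established the oriented Kesten--McKay law. For Erd\H os--R\'enyi digraphs, Alt and Timhadjelt \cite{AT} proved complete delocalization when the mean degree is at least $(1+\delta)\log n$.

\subsection{Existing methods: test projections, resampling, entropy}

The test projections of \cite{RV1,LT} rely on concentration and small ball estimates for a single column. These are not available when a column has only $d$ nonzero entries.

For \emph{undirected} regular graphs of fixed degree, complete delocalization was proved by local resampling in \cite{BHY,HY}. The directed problem has an additional difficulty at the edge $|z|=\sqrt d$. There the singular value density of $A-z$ has a cusp at zero, and one must reach the scale $n^{-3/4+o(1)}$.

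Backhausz and Szegedy \cite{BS} used an entropy inequality to show that almost eigenvectors of undirected regular graphs are nearly Gaussian; see \cite{HHW} for a recent use of entropy in that setting. The theorem of \cite{BS} gives no rate and allows the limiting variance to be zero. It therefore does not yield no-gaps estimates.

\subsection{Main results}

Fix $\kappa\in(0,1)$. Put $\Omega=\{|z|\le d\}$ if $d\ge3$, and $\Omega=\{\kappa\le|z|\le2\}$ if $d=2$. An \emph{admissible pair} $(z,v)$ consists of an eigenvalue $z\in\Omega$ and a corresponding nontrivial unit eigenvector $v$. For $d\ge3$ this includes every nontrivial unit eigenvector.

\begin{thA}
For every $\eps>0$ and all large $n$, with probability at least $1-n^{-1+\eps}$ every admissible pair satisfies $\|v\|_\infty\le n^{-1/2+\eps}$.
\end{thA}

Let $\mathcal N_v$ be the law of the centered Gaussian variable $\xi\in\C$ with $\E|\xi|^2=1$ and $\E\xi^2=\sum_xv_x^2$. Let $W_1,W_2$ denote the Wasserstein distances.

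\begin{thB}
There is a universal $c>0$ such that for large $n$, with probability at least $1-n^{-1/2}$, every admissible pair satisfies
$$W_1(\mu_v,\mathcal N_v)\le n^{-c},\qquad |\Im z|\,\Big|\sum_xv_x^2\Big|\le n^{-c},\qquad |z|\le\sqrt d+n^{-c}.$$
\end{thB}

The last inequality gives a polynomial rate in Coste's theorem. The first two give sharp no-gaps estimates.

\begin{thC}
There is a universal $c>0$ such that for large $n$, with probability at least $1-n^{-1/2}$, every admissible pair satisfies
$$\min_{|I|=m}\|v_I\|_2\ge c\,(m/n)^{3/2}\qquad\text{for all }n^{1-c}\le m\le n.$$
On the same event, uniformly for $n^{1-c}\le m=o(n)$,
$$\min_{|I|=m}\|v_I\|_2=(1+o(1))\begin{cases}\sqrt{\pi/6}\,(m/n)^{3/2}&\text{if $v$ is real},\\ m/(\sqrt2\,n)&\text{if }|\Im z|\ge n^{-c}.\end{cases}$$
\end{thC}

\begin{rem}
For $d=2$ the origin must be excluded, since $A$ has two equal columns with probability bounded away from zero. We do not obtain a polylogarithmic factor in Theorem A, and Theorem C does not reach sets of polylogarithmic size as the results of \cite{LT} do.
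\end{rem}

\subsection{Overview of the proof of Theorems A, B and C}

For Theorem A we reveal the edges one at a time. Each half-edge not yet used carries the self-energy of an infinite tree. This device is related to the tree extensions of \cite{BHY} and to the interpolation method \cite{FL}. With this choice the resolvent entries are approximate martingales, and the Ward identity bounds their variances.

A few steps produce large jumps. These can pass an error along only through a chain of nearby edges revealed in monotone order, and such chains are short. Near the spectral edge the Ward identity on unused half-edges eventually becomes too weak. We then use the fact that the edges revealed last are a uniform sample from all revealed edges.

For Theorem B we follow the idea of \cite{BS} of counting perturbations of an eigenvector. An eigenvector forces a set of approximate eigenvectors whose volume is governed by $1/\det(\eta^2+(A-z)^*(A-z))$. The expected volume is bounded by a convolution integral. The two bounds match because the logarithmic potential of the oriented Kesten--McKay law is given by the sharp constant in Young's inequality \cite{Bec,BL}. Thus $\mu_v$ is a near-extremizer, and so is nearly Gaussian. Stability of Young's inequality was studied by Christ \cite{Ch}. We derive the version needed here from Barthe's transport proof \cite{Ba}.

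\section{Preliminaries}

Throughout, $n$ is large, and $C,c>0$ depend on $d,\kappa$ unless stated otherwise. An event is \emph{very likely} if its probability is at least $1-n^{-100}$. We intersect only $O(n^{10})$ such events.

We use the configuration model. Put $N=dn$. Each vertex has $d$ \emph{row stubs} and $d$ \emph{column stubs}; these are the two \emph{sides}. Write $x(s)$ for the vertex of a stub $s$. Let $(\sigma_j)_{j\le N}$ and $(\tau_j)_{j\le N}$ be independent uniform orderings of the two sides. The $j$-th edge is $S_j=(\sigma_j,\tau_j)$, and $A_{xy}$ counts the edges with $x(\sigma_j)=x$ and $x(\tau_j)=y$. Both uniform models arise by conditioning on events of probability at least $c$, so it suffices to work in this model.

Let $\Gamma$ be the resulting multigraph on $[n]$, viewed as undirected, with edge labels forgotten. Given $\Gamma$, the labelling is uniform. The distance between two stubs or edges is the least distance between their vertices.

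We reveal $S_N,S_{N-1},\dots$ in this order. At \emph{level $k$} the edges $S_j$, $j>k$, are known. They generate a graph $\Gamma_k$ and a $\sigma$-field $\F_k$, and we write $\E_k=\E[\,\cdot\,|\F_k]$. The remaining stubs are \emph{open}. They form the set $H_k=H_k^r\cup H_k^c$, with $k$ stubs on each side. \emph{Step $k$} reveals $S_k$, which is uniform on $H_k^r\times H_k^c$.

We use Freedman's inequality \cite{Fr} in the following form. If $\xi_j$ is $\F_{j-1}$-measurable and $|\xi_j|\le a$, then very likely, for all $k$,
\begin{equation}\label{fr}
\Big|\sum_{j>k}(\xi_j-\E_j\xi_j)\Big|\le \frac Ca\sum_{j>k}\E_j|\xi_j|^2+Ca\log n .
\end{equation}
Also, if adapted events have conditional probabilities at most deterministic numbers $q_j$, then at least $D$ of them occur with probability at most $(\sum q_j)^D$.

Fix $\eps\in(0,1/2)$, a number $\theta=\theta(d,\kappa)<1$ specified below, and a small $\beta>0$. Set
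$$\omega=\lceil n^\eps\rceil,\qquad \lambda=n^{-\beta},\qquad \ell=\Big\lceil\frac{2\beta\log n}{\log(1/\theta)}\Big\rceil,\qquad b=C_1\beta,\qquad k^\sharp=\lfloor n^{1-2b}\rfloor .$$
Here $C_1=C_1(d,\kappa)\ge10$ is such that a ball of radius $5\ell$ contains at most $n^{b/2}$ stubs. We take $\beta$ so that $b/\eps$ is sufficiently small in terms of $d,\kappa$. Note that $\theta^\ell\le\lambda^2$. As in \cite{Bo}, a graph is \emph{tangle-free} if every ball of radius $4\ell$ contains at most one cycle.

\begin{lemma}\label{graph}
The graph $\Gamma$ is tangle-free with probability at least $1-Cn^{2b-1}$. There is a constant $D\ge10^3/\eps$, depending on $\beta$, such that very likely:
\begin{itemize}
\item[(i)] each ball of radius $3\ell$ in $\Gamma$ contains at most $D$ stubs of $H_{k^\sharp}$;
\item[(ii)] at most $D$ stubs of $H_{k^\sharp}$ have a cycle in their $(\ell+1)$-ball in $\Gamma$;
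\item[(iii)] for $\omega\le k\le k^\sharp$, at most $\lambda k$ stubs of $H_k$ are within distance $\ell$ in $\Gamma_k$ of another stub of $H_k$.
\end{itemize}
Moreover, for every fixed $C_2\ge1$, very likely all $j_1<\dots<j_m$ satisfy
\begin{equation}\label{chain}
C_2^m\prod_{i<m}\theta^{\dist_\Gamma(S_{j_i},S_{j_{i+1}})}\le n^{\beta/20}.
\end{equation}
\end{lemma}

\begin{proof}
Exploring a ball takes at most $n^{b/2}$ pairings. Each closes a cycle with conditional probability at most $Cn^{b/2-1}$. This gives the first claim.

Given $\Gamma$, the first $k^\sharp$ edges form a uniform subset. A given ball contains $m$ of them with probability at most $n^{-bm}$, which proves (i).

The probability that some $m$ of these edges have disjoint balls, each containing a cycle, is at most $(Ck^\sharp n^{b-1})^m$ for fixed $m$. Together with (i), this proves (ii) after enlarging $D$.

Next assign the labels $1,\dots,k$ successively. Each lands within distance $\ell$ of an earlier one with conditional probability at most $n^{-b}$. Very likely this happens at most $kn^{-b/2}$ times. If the two stubs of one edge are within distance $\ell$ in $\Gamma_k$, they are counted in (ii). Now (i) gives (iii).

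Finally, take $q$ so large that $\sum_{S'}\theta^{q\dist(S,S')}\le C$ for every edge $S$. A given sequence of $m$ distinct edges has increasing labels with probability $1/m!$. Hence the expected sum of the $q$-th powers of the left sides of \eqref{chain} is at most $N\sum_m(CC_2^q)^m/m!=O_{q,C_2}(n)$. Apply Markov's inequality with $q$ large.
\end{proof}

\section{Sup-norm delocalization. Proof of Theorem A}

\subsection{The partially revealed resolvent}

Fix $z\in\Omega$. Choose $\gamma>0$ so that $\eta=\omega/(n\gamma)$ and $\zeta=\eta+d\gamma$ satisfy $\gamma+\gamma^{-1}=\zeta+|z|^2/\zeta$. Equivalently,
$$1+\gamma^2=\frac\omega n+d\gamma^2+\frac{|z|^2\gamma^2}{\omega/n+d\gamma^2}.$$
A solution exists by continuity, and it satisfies $\gamma^2\ge c\omega/n$. Put
$$g=(1+\gamma^2)\mat{\zeta}{-z}{\bar z}{\zeta}^{-1}=\mat{\gamma}{\gamma z/\zeta}{-\gamma\bar z/\zeta}{\gamma}.$$
With $\varrho=\gamma|z|/\zeta\ge c|z|$ we have $\gamma^2+\varrho^2=(1+\gamma^2)\gamma/\zeta\le(1+\gamma^2)/d$. Thus $(d-1)\gamma^2+d\varrho^2\le1$, and all entries of $g$ have modulus at most some $\theta(d,\kappa)<1$. This fixes $\theta$.

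We work in $\C^n\oplus\C^n$, with one summand for each side. Let ${\bf e}_s$ be the coordinate vector of $x(s)$ on the side of $s$. At level $k$, for every stub $s$, open or not, put
$$\psi_s={\bf e}_s-\frac1k\sum_{h\in H_k\text{ on the side of }s}{\bf e}_h .$$
With $\Psi_j=(\psi_{\sigma_j},\psi_{\tau_j})$, all taken at level $k$, define
$$\A_k=\eta+\mat{0}{A-z}{-(A-z)^*}{0}+\sum_{j\le k}\Psi_jW\Psi_j^T,\qquad W=\mat{\gamma}{-1}{1}{\gamma}.$$
The sum replaces $A$ by $\E_kA$ and adds $\gamma\sum_{h\in H_k}\psi_h\psi_h^T$. So $\A_k$ depends only on $\Gamma_k$, and its Hermitian part is $\eta+\gamma\sum_{h\in H_k}\psi_h\psi_h^T$. Set
$$f_s=(1+\gamma^2)\A_k^{-1}\psi_s,\qquad R_k(s,s')=\psi_s^Tf_{s'},\qquad e_h=R_k(h,h)-\gamma .$$
We omit the index $k$ when possible.

Taking the adjoint of $\A_k$ changes the sign of its off-diagonal blocks. Hence $R(s',s)=\pm\overline{R(s,s')}$, with the sign $+$ for stubs on the same side. Every row and column of $R$ sums to zero over $H^r$ and over $H^c$. Taking the Hermitian part of $\A_k^{-1}$ gives the Ward identity
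\begin{equation}\label{ward}
\eta\|f_s\|_2^2+\gamma\sum_{h\in H_k}|R(h,s)|^2=(1+\gamma^2)R(s,s).
\end{equation}
The same computation for linear combinations shows that $R$ restricted to $H_k$ has operator norm at most $2/\gamma$.

Write $S=(\sigma,\tau)=S_k$, $\Psi=\Psi_k$, and let $\hat s$ be the stub of $S$ on the side of $s$. Step $k$ replaces $\psi_s$ by $\psi_s+\psi_{\hat s}/(k-1)$, and $\A_{k-1}=\A_k-\frac k{k-1}\Psi W\Psi^T$. The Woodbury formula gives
\begin{equation}\label{step}
\begin{gathered}
R_{k-1}(s,s')=\tilde R(s,s')+\frac{\tilde R(\hat s,s')+\tilde R(s,\hat s')}{k-1}+\frac{\tilde R(\hat s,\hat s')}{(k-1)^2},\\
\tilde R=R+R(\cdot,S)\,Q\,R(S,\cdot),
\end{gathered}
\end{equation}
where $Q=((1-1/k)B-R(S,S))^{-1}$ and $B=(1+\gamma^2)W^{-1}$. Put $w=R(\sigma,\tau)$, $u=1-1/k-w$ and $e'_h=e_h+\gamma/k$. Then
\begin{equation}\label{Q}
Q=\frac1{\mathfrak d}\mat{-e'_\tau}{-u}{\bar u}{-e'_\sigma},\qquad \mathfrak d=|u|^2+e'_\sigma e'_\tau .
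\end{equation}
Typically $Q$ is close to $Q_0=(B-\gamma)^{-1}=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The choice of $\gamma$ makes the diagonal of $Q_0$ vanish, and this is the source of the martingale property.

For a matrix indexed by stubs, let $|X(s,s')|_*=|X(s,s')|/\gamma$ if $s,s'$ are on the same side, and $|X(s,s')|_*=|X(s,s')|$ otherwise. Write $X=O_*(t)$ if all entries satisfy $|X|_*\le Ct$.

A product of three matrices which are $O_*(t_1),O_*(t_2),O_*(t_3)$, with inner indices in $S$, is $O_*(t_1t_2t_3)$. Indeed, each term of a same-side entry has a same-side factor. Also, a matrix indexed by $S$ which is $O_*(1)$ and has $|\det|\ge c$ has inverse $O_*(1)$.

\subsection{Comparison with a sum over walks}

Consider a non-backtracking walk in $\Gamma_k$ from $x(s)$ to $x(s')$. Suppose its $i$-th edge is entered through the stub $h_i$ and left through $h_i'$. Give it the weight
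$$g(s,h_1)\,Q_0(h_1,h_1')\,g(h_1',h_2)\cdots Q_0(h_m,h_m')\,g(h'_m,s'),$$
where $g$ and $Q_0$ are evaluated according to the sides. The empty walk has weight $g(s,s')$. If $s,s'$ are on the same side, an odd number of the factors equal $\gamma$. So the weight is $O_*(\theta^m)$.

Let $L_k(s,s')$ be the total weight of the walks of length at most $\ell$, and put $\Er_k=R_k-L_k$. At level $N$ we have $R_N(s,s')=g(s,s')(1_{x(s)=x(s')}-1/n)$, so $\Er_N=O_*(1/n)$.

In a graph with at most one cycle, there are at most two non-backtracking walks with given endpoints and length. Moreover, the walks with given endpoints have at most three different edge sets. Thus, if $\Gamma$ is tangle-free, $L_k(s,s')=O_*(\theta^{\dist(s,s')})$, and this entry changes at no more than three steps.

\begin{lemma}\label{det}
There is $c_0\in(0,1/2)$ with the following property. Suppose $k>\omega$, $\Gamma_{k-1}$ is tangle-free and $\max|\Er_k|_*\le\lambda$. Then $|\mathfrak d|\ge c_0$, and for all $s,s'$,
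$$|\Er_{k-1}(s,s')-\Er_k(s,s')|_*\le C\lambda^2+C\max\theta^\rho|\Er_k(h,h')|_* .$$
The maximum is over pairs $(h,h')$ obtained from $(s,s')$ by replacing one or both stubs by stubs of $S_k$. The number $\rho$ is the sum of the distances in $\Gamma$ from the replaced stubs to $S_k$.
\end{lemma}

\begin{proof}
For $h,h'\in S$, let $Q'(h,h')$ be the sum over walks in $\Gamma_{k-1}$ of length between $1$ and $\ell$ with $h_1=h$ and $h_m'=h'$. In their weights, omit the first and last factors $g$. Then $Q'=O_*(1)$.

Split a walk at its first and last use of $S$, or at its first and second use. This gives
\begin{align*}
L_{k-1}&=L_k+L_k(\cdot,S)Q'L_k(S,\cdot)+O_*(\theta^\ell),\\
Q'&=Q_0+Q_0(L_k(S,S)-\gamma)Q'+O_*(\theta^\ell).
\end{align*}
The errors consist of walks with length in $(\ell,3\ell]$. Subtracting $\gamma$ removes immediate backtracking.

The second identity gives $(B-L_k(S,S))Q'=I+O(\theta^\ell)$. Hence $|\det(B-L_k(S,S))|\ge c$, and so $|\mathfrak d|\ge c_0$. It also gives $Q'=(B-L_k(S,S))^{-1}+O_*(\theta^\ell)$. The resolvent identity then yields
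$$Q-Q'=O_*\big(\max|\Er_k(S,S)|_*+\lambda^2\big).$$
Now subtract the first identity from \eqref{step} and expand $R=L+\Er$.
\end{proof}

Put
$$K=\omega/\gamma^2=n\eta/\gamma\le Cn,\qquad k_1=\max(\omega,\lfloor Kn^{-3b}\rfloor).$$
Then $\gamma^2k\ge\omega^{0.9}$ for $k\ge k_1$. For $\omega<k\le k_1$ we have $k\le k^\sharp$ and $k/K\le\lambda^3$. Define
$$\Sigma=1+\sum_{h\in H_k}e_h^2,\qquad Y^r=\sum_{h\in H^r_k}e_h,\qquad Y^c=\sum_{h\in H_k^c}e_h,\qquad |Y|=\max(|Y^r|,|Y^c|).$$
An open stub is \emph{generic for $s$} if its $\ell$-ball in $\Gamma_k$ has no cycle and does not contain $x(s)$. Call a level $k\ge\omega$ \emph{regular} if the following hold.
\begin{itemize}
\item[(R0)] $\Gamma_k$ is tangle-free. If $k\le k^\sharp$, then (i)--(iii) of Lemma \ref{graph} hold for $\Gamma_k$ and $H_k$.
\item[(R1)] $\max|\Er_k|_*\le\lambda$.
\item[(R2)] If $k\ge k_1$, then $\Sigma\le\omega^{1/20}$ and $|Y|\le\omega^{1/10}/\gamma$.
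\item[(R3)] If $\omega<k\le k_1$, then $\sum_{h\text{ generic for }s}|R(h,s)|^2\le\lambda^{1/2}$ for every $s$.
\end{itemize}
Regularity is $\F_k$-measurable. Conditions (R0), (R1) and the identity \eqref{ward} imply
\begin{equation}\label{bd}
R=O_*(1),\qquad \sum_{h\in H_k}|R(h,s)|^2\le C\quad\text{for all }s.
\end{equation}
Let $\chi=\chi_k$ be the indicator that level $k$ is regular and $|\mathfrak d|\ge c_0$ at step $k$.

\subsection{Averaged estimates}

Let $k>k_1$ be regular, and put $\delta=|w|+|e_\sigma e_\tau|+1/k$. By \eqref{Q},
$$1-\chi\le C\delta^2,\qquad \chi Q_{\sigma\sigma}=-e_\tau+O(|e_\tau|\delta+1/k),\qquad \chi Q_{\sigma\tau}=-1+O(\delta).$$
The other two entries satisfy analogous estimates. By \eqref{bd} and (R2), $\E_k\delta^2\le C/k$ and $\E_k[\delta^2+e_\tau^2\mid\sigma]\le C\Sigma/k$.

Let $F$ be an $\F_k$-measurable matrix on $H_k$ with $\E_kF(\sigma,\tau)=\E_kF(\tau,\sigma)=0$. Condition on one stub in the diagonal terms, and use the Cauchy--Schwarz inequality in the others. We get
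\begin{align}
\E_k\chi\tr(QF(S,S))&=-\frac{Y^c}{k^2}\sum_{h\in H^r}F_{hh}-\frac{Y^r}{k^2}\sum_{h\in H^c}F_{hh}\notag\\
&\qquad+O\Big(\frac{\Sigma}{k^2}\sum_h|F_{hh}|+\frac{\|F\|_{HS}}{k^{3/2}}\Big),\label{mean}\\
\E_k\chi|\tr(QF(S,S))|^2&\le C\Sigma k^{-2}\|F\|_{HS}^2.\label{var}
\end{align}

\begin{lemma}\label{avg}
Very likely the following holds for all $k\ge k_1$: if $\chi_j=1$ for all $j>k$, then (R2) holds at level $k$.
\end{lemma}

\begin{proof}
Consider a step $k>k_1$ with $\chi=1$. Let $R^\circ$ be the restriction of $R$ to $H_k$ with its diagonal set to zero. Put $\Delta_h=R^\circ(h,S)QR^\circ(S,h)$. Then $\sum_h|\Delta_h|\le C$, and $\Delta_h=O(|w|^2)$ for $h\in S$.

For open $h\notin S$, formula \eqref{step} replaces $e_h$ by $e_h+\Delta_h+r_h$, where $\|r\|_2\le C/k$. Since the $\psi_h$ sum to zero on each side, the $r_h$ sum to $O(1/k)$ on each side.

For bounded weights $\phi_h$ we have $\sum_h\phi_h\Delta_h=\tr(QF(S,S))$, with $F=R^\circ\operatorname{diag}(\phi)R^\circ$. This $F$ has the required zero means, because $R^\circ(h,\cdot)$ and $R^\circ(\cdot,h)$ sum to zero over the side opposite to $h$. By \eqref{bd} and the operator norm bound,
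$$\|F\|_{HS}\le C\|\phi\|_2/\gamma,\qquad \sum_h|F_{hh}|\le C\|\phi\|_1 .$$

\emph{The bound on $\Sigma$.} Taking $\phi=e$, we have
$$\Sigma_{k-1}-\Sigma_k\le\xi:=2\tr(QF(S,S))+\sum_h\Delta_h^2+C|w|^2+C\sqrt\Sigma/k,\qquad |\xi|\le C.$$
By \eqref{mean}, \eqref{var} and $\gamma^2k\ge\omega^{0.9}$, the trace term multiplied by $\chi$ has conditional mean and second moment $O(1/k)$. Put $\varkappa_k=k^{-1}\sum_{h,h'}|R^\circ(h,h')|^4$. The bounds on the entries of $Q$ give $\E_k\chi\sum_h\Delta_h^2\le C(\varkappa_k\Sigma+1)/k$.

Applying \eqref{fr} to $\chi\xi$, we obtain
$$\Sigma_k\le C\log n+C\sum_{j>k}\frac{\varkappa_j\Sigma_j+\sqrt{\Sigma_j}}j .$$
Always $\varkappa_j\le C$. For $j\le k^\sharp$, property (iii) and (R1) give $\varkappa_j\le C\lambda$. Use $\sqrt\Sigma\le\Sigma/\log n+\log n$ and Gronwall's inequality. This yields $\Sigma_k\le n^{Cb}$ with $C$ independent of $\beta$, and hence $\Sigma_k\le\omega^{1/20}$.

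\emph{The bound on $Y$.} Take $\phi=1_{H^r}$. Then
$$Y^r_{k-1}-Y^r_k=-e_\sigma+\tr(QF(S,S))+O(|w|^2+1/k),$$
and similarly for $Y^c$. For sides $a,a'$, let $T^{aa'}=k^{-1}\sum_{h\in H^a,h'\in H^{a'}}|R^\circ(h,h')|^2$. By \eqref{mean}, the vector $Y=(Y^r,Y^c)$ satisfies
\begin{gather*}
\E_k\chi(Y_{k-1}-Y_k)=(P_k-I)Y_k+O\Big(\frac{\omega^{1/20}}{k\gamma}\Big),\\
P_k=\Big(1-\frac1k\Big)I+\frac1k\mat{T^{rc}}{-T^{rr}}{-T^{cc}}{T^{rc}}.
\end{gather*}
The Ward identity gives $\sum_{h'}|R^\circ(h',h)|^2\le1+(\gamma^{-1}-\gamma)e_h$. Therefore
$$\|P_k\|_{\infty\to\infty}\le1+\frac{|Y|}{k^2\gamma}\le1+\frac{\omega^{1/10}}{k^2\gamma^2}.$$
The product of these bounds over $k>k_1$ is at most $2$.

The increments of $Y$ are bounded. By \eqref{var} their conditional second moments are at most $C\omega^{1/20}/(k\gamma^2)$. So \eqref{fr} with $a=C/\gamma$ bounds the martingale part of $Y$ by $C\omega^{1/20}\gamma^{-1}\log n$ at all levels. Subtract this martingale from $Y$ and iterate, using $P_k-I=O(1/k)$ and $|Y_N|\le d$. We get $|Y_k|\le C\omega^{1/20}\gamma^{-1}\log^2n$, as required.
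\end{proof}

\subsection{The last levels}

In the rest of this section, constants may also depend on $\beta$ and $D$. The next lemma transfers the bound on $\|f_s\|_2$ in \eqref{ward} to the open stubs.

\begin{lemma}\label{last}
Very likely, (R0) and (R1) imply (R3) at every level $\omega<k\le k_1$.
\end{lemma}

\begin{proof}
Fix $k$ and $s$. Suppose that (R0) and (R1) hold but the inequality in (R3) fails. Put $a_h=R_k(h,s)$. All but $2D$ open stubs are generic for $s$, and these satisfy $|a_h|\le\lambda$. Their mean on either side is $O(1/k)$.

For a quadruple $(\sigma,\tau,\sigma',\tau')$ of generic stubs, define
\begin{gather*}
\mathrm{gap}=\|(a_\sigma-a_{\sigma'},a_\tau-a_{\tau'})\|_2,\\
\mathrm{size}=\max(k^{-1/2},|a_\sigma|,|a_\tau|,|a_{\sigma'}|,|a_{\tau'}|).
\end{gather*}
For a uniform quadruple, $\E\,\mathrm{gap}^2\ge\lambda^{1/2}/k$ and $\E\,\mathrm{size}^2\le C/k$. Quadruples with $\mathrm{gap}\le\lambda^{1/2}\mathrm{size}$ contribute at most $C\lambda/k$ to the first mean. So there is a dyadic $t\in[k^{-1/2},2\lambda]$ such that the quadruples with $\mathrm{size}\le t$ and $\mathrm{gap}\ge\lambda^{1/2}t/2$ form a proportion at least
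$$\phi_t=\frac{c\lambda^{1/2}}{kt^2\log n}\gg\frac1k .$$

Fix a large integer $m$. Let $\mathcal B_t$ be the event that the next $2m$ edges form $m$ such quadruples, and that their $4m$ stubs are at mutual distances greater than $\ell$ in $\Gamma_k$. By (i), $\mathcal B_t$ has conditional probability at least $(\phi_t/4)^m$.

On $\mathcal B_t$, apply \eqref{step} $2m$ times. By induction, entries between stubs of different edges among these remain $O_*(\lambda)$, as do their entries with $s$. The block of each unrevealed edge remains $\gamma I+O_*(\lambda)$. Thus $Q=Q_0+O_*(\lambda)$ at each step, and $R(s,s)$ remains $O(\gamma)$.

For each of these edges $S'$, the vector $R(S',s)$ changes by $O(\lambda t+1/k)=O(\lambda t)$ at every step but one. At the step revealing $S'$, it is multiplied by $I+\gamma Q_0$, up to the same error. This matrix is $\sqrt{1+\gamma^2}$ times an orthogonal matrix. So at level $k-2m$ every quadruple still has gap at least $\lambda^{1/2}t/3$.

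A gap is formed from differences of coordinates of $f_s$. Hence each quadruple contains a stub at which $|f_s|\ge c\lambda^{1/2}t$, with $f_s$ taken at level $k-2m$. Also $\|f_s\|_2^2\le C\gamma/\eta=Cn/K$ by \eqref{ward}.

Now condition on $\Gamma_{k-2m}$, which determines $f_s$. The last $2m$ edges revealed are a uniform sample from at least $N/2$ edges. So the event in the preceding paragraph has probability at most $(C/(K\lambda t^2))^m$. Dividing by $(\phi_t/4)^m$ and summing over $t$, we bound the original probability by
$$C\log n\,\Big(\frac{Ck\log n}{K\lambda^{3/2}}\Big)^m\le\lambda^m .$$
The constants here depend on $m$, which is harmless for large $n$. Take $m$ large and sum over $k$ and $s$.
\end{proof}

\subsection{The entrywise estimate}

For a pair of stubs $(s,s')$, put $J_k=\chi_k(R_{k-1}-R_k)(s,s')$. A step $k>k_1$ is \emph{exceptional} if $|J_k|_*>\lambda^2$. A step $\omega<k\le k_1$ is \emph{exceptional} if $\sigma_k$ or $\tau_k$ fails to be generic for both $s$ and $s'$, or if they are within distance $\ell$ of each other in $\Gamma_k$. Let $J'_k=J_k$ at non-exceptional steps, and $J'_k=0$ otherwise.

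\begin{lemma}\label{entry}
We have $J'_k=O_*(\lambda^2)$. With probability at least $1-n^{-90}$, for each pair $(s,s')$ there are at most $4D$ exceptional steps, and $|\sum_{j>k}J'_j|_*\le\lambda^{6/5}$ for all $k\ge\omega$.
\end{lemma}

\begin{proof}
First let $k>k_1$. Apply \eqref{mean} and \eqref{var} to $F(h,h')=R(h,s')R(s,h')$. The remaining terms in \eqref{step} are $O((|R(s,S)|+|R(S,s')|)/k+k^{-2})$. Since $|Y|\le\sqrt k$, we obtain
$$|\E_kJ_k|\le Ck^{-3/2},\qquad \E_k|J_k|^2\le C\omega^{1/20}k^{-2}.$$
As $\gamma^2k_1\ge\omega^{0.9}$, it follows that
$$\sum_{k>k_1}|\E_kJ_k|_*\le C\omega^{-0.45},\qquad \sum_{k>k_1}\E_k|J_k|_*^2\le C\omega^{-0.85}.$$
By Chebyshev's inequality, the conditional probabilities of exceptional steps have deterministic bounds with sum at most $\omega^{-1/2}$. Very likely there are at most $D$ such steps. Removing them changes the total drift by at most $C\omega^{-0.85}\lambda^{-2}\le\lambda^2$.

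Now let $k\le k_1$. By Lemma \ref{graph}(i),(ii), at most $3D$ of these steps are exceptional. At a non-exceptional step from a regular level,
$$R(s,S),\ R(S,s'),\ R(S,S)-\gamma I,\ Q-Q_0\quad\text{are all }O_*(\lambda).$$
So $J'_k=O_*(\lambda^2)$. Moreover, the off-diagonal entries of $Q-Q_0$ are $O(|w|+\gamma^2\lambda^2+1/k)$.

All expectations in the rest of this proof are restricted to non-exceptional steps. By (R3) we have, for $h,h'\in S$,
$$\E_k|R(s,h)R(h',s')|\le C\lambda^{1/2}/k.$$
For $h\ne h'$ we also have
$$\E_k|R(s,h)R(h',s')|_*^2\le C\lambda^{5/2}/k,$$
where the norm is that of the pair $(s,s')$. To see this, bound one factor by its maximum, choosing the same-side factor if $s,s'$ are on the same side, and apply (R3) to the other.

These bounds and $\E_k|w|^2\le C/k$ show that $R(s,S)(Q-Q_0)R(S,s')$ has mean $O_*(\lambda^{5/4}/k)$. They also give $\E_k|J_k'|_*^2\le C\lambda^{5/2}/k$.

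Up to $O_*(\lambda^2/k)$, the rest of the increment is $R(s,S)Q_0R(S,s')$ plus $1/(k-1)$ times expressions linear in $R(s,S)$ and $R(S,s')$ with constant coefficients. The rows and columns of $R$ are centered, and at most $3D$ stubs are not generic. So these terms have mean $O_*(k^{-2})$ over pairs of generic stubs. Excluding pairs within distance $\ell$, an event of probability at most $D/k$, changes the mean by $O_*(\lambda^2/k)$. Thus $\E_kJ'_k=O_*(\lambda^{5/4}/k)$.

Finally, \eqref{fr} with $a=\lambda^{5/4}$ bounds all partial sums by $C\lambda^{5/4}\log n\le\lambda^{6/5}$.
\end{proof}

\begin{prop}\label{reg}
For each $z\in\Omega$, the probability that $\Gamma$ is tangle-free and some level $k\ge\omega$ is not regular is at most $n^{-80}$.
\end{prop}

\begin{proof}
Work on the events of Lemmas \ref{graph}, \ref{avg}, \ref{last} and \ref{entry}, and suppose all levels above $k$ are regular. Lemma \ref{det} gives $\chi_j=1$ for $j>k$. Conditions (R0) and (R2) hold at level $k$, and (R3) follows from (R1). It remains to prove (R1).

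Let $i\ge k$ and fix $(s,s')$. At most $4D+3$ steps are exceptional or change $L(s,s')$. Apply Lemma \ref{det} to these steps and Lemma \ref{entry} to the others. For a suitable constant $C_2$, either $|\Er_i(s,s')|_*\le6\lambda^{6/5}$, or
$$|\Er_i(s,s')|_*\le C_2\theta^\rho|\Er_j(h,h')|_*$$
for some $j>i$. Here $(h,h')$ and $\rho$ are as in Lemma \ref{det} for the edge $S_j$.

Iterate this alternative, starting from $i=k$. The level increases each time, so the iteration ends. The edges used to replace the first stub have increasing labels, and so do those used for the second. By \eqref{chain}, the accumulated factor is at most $(n^{\beta/20})^2$. Therefore $|\Er_k(s,s')|_*\le6\lambda^{11/10}\le\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take a $1/n$-net in $\Omega$ of size $O(n^2)$. By Proposition \ref{reg} and Markov's inequality, with probability at least $1-Cn^{2b-1}$ the graph $\Gamma$ has the following property: for at least three quarters of the labellings, level $\omega$ is regular at all points of the net.

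Fix such a graph, an admissible pair $(z_0,v)$, and a net point $z$ within $1/n$ of $z_0$. The mean of $\sum_{j\le\omega}|v_{x(\tau_j)}|^2$ over labellings is $\omega/n$. So we can choose a labelling for which this sum is at most $2\omega/n$ and level $\omega$ is regular.

At this level, the vector ${\bf v}=(0,v)$ satisfies
$$\A_\omega{\bf v}=\eta{\bf v}+((A-z)v,0)+\sum_{j\le\omega}(\gamma\psi_{\tau_j}-\psi_{\sigma_j})\,\psi_{\tau_j}^T{\bf v}.$$
Centering decreases a sum of squares, so $\sum_{j\le\omega}|\psi_{\tau_j}^T{\bf v}|^2\le2\omega/n$. Multiply the identity by $\psi_s^T\A_\omega^{-1}$ and use \eqref{ward} and \eqref{bd}. Since $\gamma\eta=\omega/n$ and $\gamma/\eta\le n$,
$$|\psi_s^T{\bf v}|\le C\sqrt{\gamma/\eta}\,(\eta+1/n)+C\sqrt{\omega/n}\le C\sqrt{\omega/n}.$$
For column stubs, $\psi_s^T{\bf v}$ equals $v_{x(s)}$ minus a constant independent of $s$. As $\sum_xv_x=0$, we conclude that $\|v\|_\infty\le C\sqrt{\omega/n}$.
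\end{proof}

\section{Distribution of the coordinates. Proof of Theorems B and C}

This section has its own notation. Let $z\in\Omega\setminus\{0\}$, and put $\alpha_0=-z$, $\alpha_1=\dots=\alpha_d=1$. Let $M$ be $A-z$ with its rows permuted uniformly at random. Then
$$(Mu)_j=\sum_{a=0}^d\alpha_au_{x(j,a)}.$$
Here $(x(j,0))_j$ is a uniform permutation of $[n]$. The array $(x(j,a))_{j\le n,\,a\ge1}$ is an independent uniform ordering of $d$ copies of $[n]$.

For $|z|^2<d$ put
\begin{gather*}
p=\frac{d-|z|^2}{d^2-|z|^2},\qquad p_0=1-dp,\qquad p_1=\dots=p_d=p,\\
2U(z)=\log d+(d-1)\log(1-p).
\end{gather*}
Direct substitution gives
\begin{equation}\label{pid}
|\alpha_a|^2=\frac{p_a(1-p_a)}{p(1-p)},\qquad e^{2U}=\frac{\prod_{a=0}^d(1-p_a)}{p(1-p)}.
\end{equation}
For $|z|^2\ge d$ put $p=0$ and $U(z)=\log|z|$. Finally, set $\eta=n^{-1/16}$ and $\delta=\eta^{2/3}$.

\subsection{A determinant and a first moment}

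The use of exterior powers in the next proof follows \cite{HPS}.

\begin{lemma}\label{edet}
We have $\E\det(\eta^2+M^*M)\le\exp(2nU+Cn\delta)$.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
$$\det(\eta^2+M^*M)=\sum_m\eta^{2(n-m)}\sum_{|I|=|J|=m}|\det M_{I,J}|^2.$$
Factor $M=\mathcal B\Pi\mathcal C$. Here $\Pi$ is a uniform element of $S_n\times S_{dn}$ acting on $\C^n\oplus\C^{dn}$. Row $j$ of $\mathcal B$ has the entries $\alpha_a$ at the positions $(j,a)$. Column $x$ of $\mathcal C$ is the indicator of the $1+d$ copies of $x$.

Thus $\det M_{I,J}$ is a matrix coefficient of $\bigoplus_{m_0+m_1=m}\Lambda^{m_0}\C^n\otimes\Lambda^{m_1}\C^{dn}$. In each summand, the two vectors defining it have squared norms $\binom m{m_0}d^{m_1}$ and $\binom m{m_0}d^{m_1}|z|^{2m_0}$.

Exterior powers of the standard representation of a symmetric group are irreducible \cite[Proposition 3.12]{FH}. So each summand splits into at most four irreducibles, each of dimension at least $\binom n{m_0}\binom{dn}{m_1}/(dn^2)$. Schur orthogonality and the Cauchy--Schwarz inequality give, with $j=n-m$,
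\begin{align*}
\E|\det M_{I,J}|^2&\le n^C\max_{m_0+m_1=m}\frac{\binom m{m_0}^2d^{2m_1}|z|^{2m_0}}{\binom n{m_0}\binom{dn}{m_1}}\\
&\le n^C\binom{dn}j\max_{m_0+m_1=n}\frac{\binom n{m_0}d^{2m_1}|z|^{2m_0}}{\binom{dn}{m_1}}.
\end{align*}
The second inequality uses $\binom m{m_0}\le\binom n{m_0}$ and $\binom{dn}{m_1+j}\le\binom{dn}{m_1}\binom{dn}j$.

For $m_1=dyn$, the last fraction is at most $n^Ce^{nh(y)}$, where
$$h(y)=(1-dy)\log\frac{|z|^2}{1-dy}+dy\log d+d(1-y)\log(1-y).$$
The derivative $h'(y)=d\log\frac{d(1-dy)}{|z|^2(1-y)}$ is decreasing, and $\max h=h(p)=2U$. Finally, $\sum_j\eta^{2j}\binom nj^2\binom{dn}j\le e^{3dn\delta}$.
\end{proof}

Cover the disc of radius $1/\eta$ by $O(\eta^{-10})$ grid squares of side $\eta^4$. The \emph{histogram} of a vector with coordinates in this disc is the probability density which is constant on each square and gives it the proportion of coordinates lying there. There are at most $e^{\eta n}$ histograms.

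Let $\varphi$ and $\tilde\varphi$ be the circular Gaussian densities on $\C$ with variances $\eta^6$ and $\eta^6/(1-\eta)$. The inequality $|y'|^2\ge(1-\eta)|y|^2-|y-y'|^2/\eta$ gives
\begin{equation}\label{phi}
\varphi(y')\le e^{C\eta}\tilde\varphi(y)\qquad\text{whenever }|y-y'|\le C\eta^4.
\end{equation}

\begin{prop}\label{first}
Fix $z$, a probability vector $(q_0,\dots,q_d)$ with $q_1=\dots=q_d$, and a $1$-Lipschitz function $\Phi:\C^d\to\R$. Very likely, the following holds for every $w\in\C^n$ with $\|w\|_\infty\le1/(2\eta)$ and $\|Mw\|_2\le n^{1/4}$. There is a histogram $f$, which can be coupled with the empirical law of $w$ at distance at most $2\eta$, such that
$$I(f):=\int_{\C^{d+1}}\tilde\varphi\Big(\sum_a\alpha_ay_a\Big)e^{\Phi(y_1,\dots,y_d)}\prod_af(y_a)^{1-q_a}\,dy\ \ge\ e^{\bar\Phi(w)-2U-C\delta}.$$
Here $\bar\Phi(w)=n^{-1}\sum_j\Phi(w_{x(j,1)},\dots,w_{x(j,d)})$ and $f^0=1$.
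\end{prop}

\begin{proof}
Let $V_f$ be the set of vectors with histogram $f$, and put $h=-\int f\log f$. On $V_f$ we have $\prod_xf(u_x)=e^{-nh}$, so $\operatorname{vol}V_f\le e^{nh}$. Define
$$Z_f=\int_{V_f}e^{n\bar\Phi(u)}\prod_j\varphi((Mu)_j)\,du .$$

Fix $u\in V_f$, and let $y_{j,a}$ be independent with density $f$. Let $\mathcal H$ be the event that both $(y_{j,0})$ and $(y_{j,a})_{a\ge1}$ have histogram $f$. This is the most likely outcome of two multinomial samples, so its probability is at least $e^{-\eta n}$. Given $\mathcal H$, the squares containing the $y_{j,a}$ have the same joint law as those containing the $u_{x(j,a)}$. On $\mathcal H$ we also have $\prod_{j,a}f(y_{j,a})^{-q_a}=e^{nh}$.

Use \eqref{phi}, insert this last product, and then drop the restriction to $\mathcal H$. The expected integrand of $Z_f$ is at most $e^{C\eta n-nh}I(f)^n$. Hence $\E Z_f\le e^{C\eta n}I(f)^n$. By Markov's inequality and Lemma \ref{edet}, very likely
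$$Z_f\le e^{C\eta n}I(f)^n\ \text{ for all }f,\qquad \det(\eta^2+M^*M)\le e^{2nU+Cn\delta}.$$

Given $w$, integrate over $u=w+y$ with $\|y\|_\infty\le\eta$. Averaging over $y\mapsto-y$ and using convexity of the exponential, we get
$$\int\prod_j\varphi((Mu)_j)\,du\ge \frac{e^{-\|Mw\|_2^2/\eta^6}}{(\pi\eta^6)^n}\int_{\|y\|_\infty\le\eta}e^{-(\|My\|_2^2+\eta^2\|y\|_2^2)/\eta^6}\,dy .$$
The coordinates of the Gaussian measure on the right have variances at most $\eta^4$. So the domain carries at least half of its mass, and the right side is at least $e^{-\eta^2n}/(2\det(\eta^2+M^*M))$.

On this domain $\bar\Phi(u)\ge\bar\Phi(w)-C\eta$. One of the at most $e^{\eta n}$ histograms meeting it therefore has $Z_f\ge e^{n\bar\Phi(w)-2nU-Cn\delta}$. Compare the two bounds on $Z_f$.
\end{proof}

\subsection{Near equality in Young's inequality}

Let $0<|z|^2<d$. For densities $f_0,\dots,f_d$ on $\R$, define
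$$\mathcal T(f_0,\dots,f_d)=\int_{\R^{d+1}}\delta_0\Big(\sum_a|\alpha_a|y_a\Big)\prod_af_a(y_a)^{1-p_a}\,dy,$$
where $\delta_0$ is the Dirac mass.

\begin{lemma}\label{young}
Let the $f_a$ be bounded, piecewise continuous probability densities, each supported in an interval of length at most $B$. Then $\mathcal T\le e^{-U}$.

Suppose $\mathcal T\ge(1-C\delta)e^{-U}$, and put $\epsilon=CB\delta^{1/6}p^{-1/4}$. Then $f_1$ is within $W_2$-distance $\epsilon$ of the Gaussian with the same mean and variance. The standard deviations $s_a$ of the $f_a$ satisfy $|z||s_0-s_1|\le\epsilon$.
\end{lemma}

\begin{proof}
By approximation from above, we may assume that $f_a$ is continuous and positive on an open interval, and zero elsewhere. Let $T_a$ be the increasing map sending $f_a$ to the standard Gaussian law.

Give $\R^{d+1}$ the inner product $\sum_a(1-p_a)y_ay_a'$. By \eqref{pid}, the hyperplane $E=\{\sum|\alpha_a|y_a=0\}$ has unit normal $\nu_a=\sqrt{p_a/(1-p_a)}$. A standard Gaussian vector $G$ in $E$ has $\E G_a^2=1$. Its other correlations are $-\nu_a\nu_{a'}$, that is,
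$$\rho_{0a}=-\frac{|z|}d,\qquad \rho_{aa'}=-\frac{d-|z|^2}{d(d-1)}\qquad(1\le a\ne a'\le d).$$
Also $\mathcal T=e^{-U}\int_E\prod f_a^{1-p_a}$, where $E$ carries its Euclidean volume. The constant is found by inserting standard Gaussians and using \eqref{pid}.

For $y\in E$ in the product of the intervals, write $(T_a(y_a))_a=\Theta(y)+\Delta(y)\nu$ with $\Theta(y)\in E$. The differential of $\Theta$ is the compression of $\operatorname{diag}(T_a')$ to $E$. It is positive definite on a convex domain, so $\Theta$ is injective. By the arithmetic-geometric mean inequality,
$$\det\nabla\Theta=\prod_aT_a'\cdot\sum_a\frac{p_a}{T_a'}\ge\prod_a(T_a')^{1-p_a}.$$
Since $f_a=(2\pi)^{-1/2}e^{-T_a^2/2}T_a'$, a change of variables gives
$$e^U\mathcal T\le\E\big[1_{\{G\in\operatorname{range}\Theta\}}e^{-\Delta(\Theta^{-1}G)^2/2}\big]\le1 .$$

Now assume near equality. With probability $1-O(\delta^{1/3})$, we have $G=\Theta(y)$ with $|\Delta(y)|\le\delta^{1/3}$. Writing $F_a=T_a^{-1}$, on this event
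$$\sum_a|\alpha_a|F_a(G_a+\Delta\nu_a)=0 .$$
Each $F_a$ is increasing, with range of length at most $B$. So $\E[F_a(G_a+t)-F_a(G_a-t)]\le CBt$ for $t>0$. Moreover $\nu_a\le Cp^{-1/2}$. Hence $X=\sum_a|\alpha_a|F_a(G_a)$ satisfies $\E|X|\le CB\delta^{1/3}p^{-1/2}$. Since $|X|\le CB$, we get $\E X^2\le\epsilon^2$.

Let $c_{a,m}$ be the coefficients of $F_a$ in the orthonormal Hermite basis, and put $t_m=(|\alpha_a|c_{a,m})_a$. Then
$$\E X^2=\sum_{m\ge0}\langle\rho^{\circ m}t_m,t_m\rangle,$$
where $\rho^{\circ m}$ is the entrywise power of the correlation matrix. All terms are nonnegative.

A vector $t$ in the kernel of $\rho^{\circ2}$ would give a quadratic form $\sum t_ay_a^2$ vanishing on $E$. Such a form is divisible by $\sum|\alpha_a|y_a$, so it has rank at most two and involves at most two variables. At least three of the $\alpha_a$ are nonzero, and so $t=0$. This reasoning also applies when $|z|^2=d$, and when $z=0$ and $d\ge3$. By compactness, $\rho^{\circ2}\succeq cI$. The Schur product theorem then gives $\rho^{\circ m}\succeq cI$ for all $m\ge2$.

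Thus $|\alpha_a|\,\|F_a(G_a)-c_{a,0}-c_{a,1}G_a\|_{L^2}\le C\epsilon$. Similarly, $\rho$ has kernel spanned by $(|\alpha_a|)_a$, and its other eigenvalues are at least $c$. This gives $|z||c_{0,1}-c_{1,1}|\le C\epsilon$. Both conclusions follow, because $F_a(G_a)$ has law $f_a$ and $c_{a,1}\ge0$.
\end{proof}

\subsection{Proof of Theorems B and C}

\begin{proof}[Proof of Theorem B]
Put $B=n^{1/1000}$. By Theorem A, we may assume that $w=\sqrt n\,v$ satisfies $\|w\|_\infty\le B$ for all admissible pairs. Replace the eigenvalue by a nearest point $z$ of a $1/n$-net in $\Omega\setminus\{0\}$. Then $\|Mw\|_2\le n^{-1/2}$. We apply Proposition \ref{first} at all net points, with the choices of $(q_a)$ and $\Phi$ made below.

Write $m_2=\sum v_x^2$ and $\langle\xi,y\rangle=\Re(\bar\xi y)$. Let $\hat\mu$ be the characteristic function of $\mu_v$, and put
$$V(\xi)=\int\langle\xi,y\rangle^2\,d\mu_v(y)=\tfrac12\big(|\xi|^2+\Re(\bar\xi^2m_2)\big).$$
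We will prove the last two assertions of the theorem, together with
\begin{equation}\label{char}
|\hat\mu(\xi)-e^{-V(\xi)/2}|\le n^{-c}(1+|\xi|)^3\qquad(\xi\in\C).
\end{equation}

\emph{Case 1: $|z|^2\le d-\delta^{1/3}$.} Take $q_a=p_a$ and $\Phi=0$. Since $\tilde\varphi$ is a probability density, there is $y_*\in\C$ with
$$\int_{\C^{d+1}}\delta_0\Big(\sum_a\alpha_ay_a-y_*\Big)\prod_af(y_a)^{1-p_a}\,dy\ge e^{-2U-C\delta}.$$
Remove $y_*$ by translating $y_1$. Fix an angle $\phi$, and use the variables $e^{i\phi}\alpha_ay_a/|\alpha_a|$. Integrate out their imaginary parts using the first assertion of Lemma \ref{young} and homogeneity. The marginal densities of the real parts then satisfy $\mathcal T\ge e^{-U-C\delta}$.

Apply the second assertion. Since $p\ge c\delta^{1/3}$, its error is at most $CB\delta^{1/12}\le n^{-c}$. So every one-dimensional marginal of $\mu_v$ is within $W_2$-distance $Cn^{-c}$ of the corresponding marginal of $\mathcal N_v$. This gives \eqref{char}. The comparison of standard deviations gives
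$$|z|\,\big|\Re\big(e^{2i\phi}m_2(z^2/|z|^2-1)\big)\big|\le Cn^{-c}\qquad\text{for all }\phi.$$
Hence $|\Im z||m_2|\le Cn^{-c}$.

\emph{Case 2: $|z|^2>d-\delta^{1/3}$.} Put $t=\delta^{1/6}$, so that $2U\le\log|z|^2+Ct^2$. Take $q_0=1$, $q_1=\dots=q_d=0$, and
$$\Phi=t\,\Re\big(\iota\,e^{i\langle\xi,y_1+\dots+y_d\rangle}\big).$$
Here $\iota\in\{\pm1,\pm i\}$, and $\xi$ ranges over a $1/n$-net of $\{|\xi|\le1/(dt)\}$. Integrating over $y_0$ gives
$$I(f)=|z|^{-2}\int e^\Phi\, df^{\otimes d}\le|z|^{-2}\exp\Big(\int\Phi\,df^{\otimes d}+t^2\Big).$$
Proposition \ref{first} therefore yields $\bar\Phi(w)\le\int\Phi\,df^{\otimes d}+Ct^2$. Use $\|Aw-zw\|_2\le n^{-1/2}$ and all four values of $\iota$. We get
\begin{equation}\label{clt}
|\hat\mu(\bar z\xi)-\hat\mu(\xi)^d|\le Ct\qquad\text{for }|\xi|\le1/(dt).
\end{equation}

The measure $\mu_v$ has mean zero and third absolute moment at most $B$. Thus $\hat\mu(\xi)=1-V(\xi)/2+O(B|\xi|^3)$. Insert this in \eqref{clt} for $|\xi|=t^{1/3}$. By homogeneity,
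$$|V(\bar z\xi)-dV(\xi)|\le CBt^{1/3}|\xi|^2\qquad\text{for all }\xi.$$
It follows that $\big||z|^2-d\big|+|z^2-d||m_2|\le CBt^{1/3}$. This proves $|z|\le\sqrt d+n^{-c}$ and $|\Im z||m_2|\le n^{-c}$.

Let $D(\xi)$ be the left side of \eqref{char}. We have $D(\xi)\le CB|\xi|^3$ and, in the range of \eqref{clt},
$$D(\bar z\xi)\le dD(\xi)+Ct+CBt^{1/3}|\xi|^2.$$
Iterate $m$ times, where $d^m\asymp t^{-1/2}$. As $|z|^{2j}\asymp d^j$ for $j\le m$, we obtain
$$D(\xi)\le C\big(Bt^{1/4}|\xi|^3+t^{1/2}+mBt^{1/3}|\xi|^2\big).$$
This proves \eqref{char} for $|\xi|\le1/(dt)$. For larger $\xi$ it is trivial.

In both cases, convolve $\mu_v$ and $\mathcal N_v$ with a circular Gaussian of variance $s^2$. By \eqref{char}, the resulting densities differ by at most $Cn^{-c}s^{-5}$. Truncating at radius $1/s$ and using second moments gives $W_1(\mu_v,\mathcal N_v)\le Cs+Cn^{-c}s^{-8}$. Take $s=n^{-c/9}$ and decrease $c$.
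\end{proof}

\begin{proof}[Proof of Theorem C]
Let $q$ be the quantile function of $|y|$ under $\mu_v$. Then
$$\min_{|I|=m}\|v_I\|_2^2=\int_0^{m/n}q(t)^2\,dt .$$
Let $c_1$ be the exponent in Theorem B. The laws of $|y|$ under $\mu_v$ and $\mathcal N_v$ are within L\'evy distance $n^{-c_1/2}$.

Some real marginal of $\mathcal N_v$ has variance at least $1/2$, so $\mathcal N_v\{|y|\le r\}\le2r$. Hence $q(t)\ge t/2-2n^{-c_1/2}$. This gives the lower bound for $c$ small enough.

If $v$ is real, $\mathcal N_v$ is the standard real Gaussian law. Its quantile function is asymptotic to $t\sqrt{\pi/2}$ as $t\to0$. If $|\Im z|\ge n^{-c}$ with $c\le c_1/10$, then $|\sum v_x^2|\le n^{-9c_1/10}$. So $\mu_v$ is within $W_1$-distance $Cn^{-9c_1/10}$ of the standard complex Gaussian law, whose quantile function is asymptotic to $\sqrt t$. Integration gives the two asymptotic formulas.
\end{proof}

\begin{thebibliography}{99}
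\bibitem{AD} A. Adhikari, A. Dembo, Spectral measure for uniform $d$-regular digraphs, preprint, 2023.
\bibitem{AT} J. Alt, S. Timhadjelt, Critical Erd\H os--R\'enyi digraph: all eigenvectors away from zero are delocalized, arXiv:2606.24887.
\bibitem{BS} \'A. Backhausz, B. Szegedy, On the almost eigenvectors of random regular graphs, Ann. Probab. 47 (2019).
\bibitem{Ba} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, Invent. Math. 134 (1998).
\bibitem{BHY} R. Bauerschmidt, J. Huang, H.-T. Yau, Local Kesten--McKay law for random regular graphs, Comm. Math. Phys. 369 (2019).
\bibitem{Bec} W. Beckner, Inequalities in Fourier analysis, Ann. of Math. 102 (1975).
\bibitem{Bo} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BL} H. J. Brascamp, E. H. Lieb, Best constants in Young's inequality, its converse, and its generalization to more than three functions, Adv. Math. 20 (1976).
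\bibitem{Ch} M. Christ, Near-extremizers of Young's inequality for Euclidean groups, Rev. Mat. Iberoam. 35 (2019).
\bibitem{CL} G. Cipolloni, B. Landon, Optimal delocalization for non-Hermitian eigenvectors, arXiv:2509.15189.
\bibitem{Coste} S. Coste, The spectral gap of sparse random digraphs, Ann. Inst. H. Poincar\'e Probab. Stat. 57 (2021).
\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau, J. Yin, Gaussian statistics for left and right eigenvectors of complex non-Hermitian matrices, arXiv:2403.19644.
\bibitem{FL} S. Franz, M. Leone, Replica bounds for optimization problems and diluted spin systems, J. Stat. Phys. 111 (2003).
\bibitem{Fr} D. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).
\bibitem{FH} W. Fulton, J. Harris, Representation Theory: A First Course, Springer, 1991.
\bibitem{HPS} C. Hall, D. Puder, W. Sawin, Ramanujan coverings of graphs, Adv. Math. 323 (2018).
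\bibitem{HH} Y. He, J. Huang, The oriented Kesten--McKay law for random regular digraphs, arXiv:2609.05297.
\bibitem{HHW} Y. He, J. Huang, X. Wang, Bulk universality of random regular graphs, arXiv:2610.08127.
\bibitem{HY} J. Huang, H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, Comm. Pure Appl. Math. 77 (2024).
\bibitem{LLTTY} A. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann, P. Youssef, Structure of eigenvectors of random regular digraphs, arXiv:1801.05575.
\bibitem{LO} K. Luh, S. O'Rourke, Eigenvector delocalization for non-Hermitian random matrices and applications, Random Structures Algorithms 57 (2020).
\bibitem{LT} A. Lytova, K. Tikhomirov, On delocalization of eigenvectors of random non-Hermitian matrices, arXiv:1810.01590.
\bibitem{RV1} M. Rudelson, R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries, Duke Math. J. 164 (2015).
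\bibitem{RV2} M. Rudelson, R. Vershynin, No-gaps delocalization for general random matrices, Geom. Funct. Anal. 26 (2016).
\end{thebibliography}

\end{document}
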